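\documentclass{amsart}
\usepackage{amsmath, amssymb}
\newtheorem{dfs}{Definition}[section]
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{qus}[dfs]{Question}
\newtheorem{cors}[dfs]{Corollary}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\drr}{\mathrm{drr}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\e}{\epsilon}

\begin{document}

\title{General position, tensor products, and the radius of comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Nuclear $C^*$-algebras, radius of comparison, $\mathcal{Z}$-stability}
\subjclass[2020]{Primary 46L35, Secondary 46L80}

\begin{abstract}
The radius of comparison was proposed as an abstract substitute for the
dimension-rank ratio of an AH algebra. We show that it behaves as a ratio of
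dimension to rank even when no homogeneous structure is available. Over a simple,
separable, unital and infinite-dimensional $C^*$-algebra $A$ with a trace, a
generic morphism whose target exceeds its source in rank by $g$ has a kernel of
dimension at most $\rc(A)/g$ in every irreducible representation. It follows that
cancellation and the homotopy groups of unitary groups are stable above rank
$\rc(A)$. If $A$ is also nuclear and $\rc(A)$ is finite, we prove that
$A\otimes B$ is $\Z$-stable for every simple, separable, unital, nuclear and
infinite-dimensional $B$. We also prove that $\rc(A\otimes B)=\rc(A)/\mu(B)$ for
every separable unital exact $B$ whose nonzero quotients have traces, where
$\mu(B)$ is the least dimension of a representation of $B$. Finally, we identify
the radius of comparison of a simple nuclear algebra with the size of its
obstruction to $\Z$-stability. The case of radius zero is the recently settled
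implication in the Toms--Winter conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Absorption of the Jiang--Su algebra $\Z$ divides the simple nuclear
$C^*$-algebras in two. The location of the dividing line is now known. The last
open part of the Toms--Winter conjecture, which asserts that strict comparison
implies $\Z$-stability, has been proved in \cite{OA1}, \cite{OA2}, and by the
combined work of Thiel (\cite{Th}) and of Evington, Hua, Schafhauser, Seth,
Tikuisis and White (\cite{E}). On the far side of the line lie the algebras of
Villadsen (\cite{V1}, \cite{V2}) and their many descendants, and there our
knowledge comes mostly from particular constructions.

Toms began a systematic study of these algebras in \cite{T1} with two invariants.
The \emph{dimension-rank ratio} $\drr(A)$ of a unital AH algebra is the infimum,
over all AH decompositions, of the limiting ratio of the dimension of the spectrum
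to the rank of the unit. The second invariant needs no decomposition. Write
$\T(D)$ for the tracial state space of a unital $C^*$-algebra $D$, and extend
traces to $\M_n(D)$ without normalising. The \emph{rank} of
$a\in\M_\infty(D)_+$ is the function $d(a)$ on $\T(D)$ with values
$d_\tau(a)=\lim_n\tau(a^{1/n})$. Inequalities between ranks are meant pointwise,
and $\precsim$ denotes Cuntz subequivalence.

\begin{dfs}[Toms, \cite{T1}]
Suppose that $\T(D)\neq\emptyset$. The radius of comparison $\rc(D)\in[0,\infty]$
is the infimum of those $r>0$ for which $d(a)+r<d(b)$ implies $a\precsim b$ for
all $a,b\in\M_\infty(D)_+$.
\end{dfs}

\noindent
(The definition in \cite{T1} uses quasitraces. The two versions agree whenever
quasitraces are traces, and so for exact algebras by \cite{Ha2}.)

The thesis of \cite{T1} is that the second invariant abstracts the first. One has
$\rc(A)\leq\drr(A)/2$ for AH algebras (\cite{T2}, \cite{BRTTW}). A bound on
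$\drr$, however, yields much more than comparison. It bounds the stable rank, and
it gives cancellation above rank $\drr(A)/2$ when $\mathrm{K}_0A$ has a unique
state. Moreover, the tensor product of two simple infinite-dimensional AH algebras
of finite dimension-rank ratio has slow dimension growth. (See Proposition 2.5,
Theorem 3.10 and Proposition 2.2 of \cite{T1}.) These facts come from counting
dimensions in a decomposition. We shall obtain their analogues, in stronger form,
from the radius of comparison alone.

Let $A$ be simple, separable, unital and infinite-dimensional, with
$\rc(A)<\infty$. Our main results are the following.
\begin{enumerate}
\item[(a)] If $p,q\in\M_n(A)$ are projections with $d(p)+g\leq d(q)$ for some
$g>0$, then a generic $x\in q\M_n(A)p$ has nullity at most $\rc(A)/g$ on the range
of $p$ in every irreducible representation (Theorem \ref{gp}).
\item[(b)] If $d(q)-d(p)>\rc(A)$, then the space of embeddings of $p$ into $q$ is
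weakly contractible. Hence cancellation holds above rank $\rc(A)$, and the unitary
group of a corner of such rank has the stable homotopy groups
(Theorem \ref{stable}).
\item[(c)] If $A$ is nuclear, then $A\otimes B$ is $\Z$-stable for \emph{every}
simple, separable, unital, nuclear and infinite-dimensional $B$
(Theorem \ref{zstable}).
\item[(d)] If $A$ is nuclear, and $B$ is separable, unital and exact with a
tracial state on each nonzero quotient, then
\[
\rc(A\otimes B)=\frac{\rc(A)}{\mu(B)},
\]
where $\mu(B)\in\{1,2,\ldots,\infty\}$ is the least dimension of a nonzero
representation of $B$ (Theorem \ref{formula}).
\item[(e)] If $A$ is nuclear, then $\rc(A)$ is exactly the rank required to absorb
the defect of an approximately central matrix algebra (Theorem \ref{qtw}).
\end{enumerate}

Some special cases were known. When $\rc(A)=0$, the statement about unitary groups
in (b) is the $\mathrm{K}$-stability theorem of \cite{E}, and Seth and Vilalta
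showed in \cite{SV} that pureness passes from a simple algebra $A$ to
$\mathrm{C}(X)\otimes A$. Asadi and Asadi-Vasfi obtained
$\rc(\mathrm{C}(X)\otimes A)=\rc(A)$ for a class of AH algebras (\cite{AA}). For
$B$ not stably finite, (c) follows from theorems of Kirchberg (see \cite{R2}).

The proofs of (c), (d) and (e) pass from (a) through uniform property $\Gamma$.
This property can fail for simple AH algebras (\cite{T3}). It holds for simple
infinite-dimensional ASH algebras of subquadratic growth (\cite{KT}) or of stable
rank one (\cite{Va}), and for simple nuclear algebras satisfying the tracial
regularity conditions of \cite{E} or \cite{OA2}. We derive the instance that we
need directly. We do not decide whether $\drr(A)=2\,\rc(A)$ for simple AH
algebras.

Section 2 contains the general position theorem, and section 3 applies it to
nonstable $\mathrm{K}$-theory. Neither section assumes nuclearity. We construct
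central sequences in section 4, treat tensor products in section 5, and prove (e)
in section 6.

\section{General position}

In this section $D$ is a unital $C^*$-algebra with $\T(D)\neq\emptyset$, and
$M=\M_n(D)$ for some $n$. We write $\her(b)=\overline{bMb}$, and $b^{\oplus m}$
for the direct sum of $m$ copies of $b$. The following facts about positive
elements are standard (cf. \cite{R1}).
\begin{enumerate}
\item[(F1)] One has $a\precsim b$ if and only if $(a-\e)_+\precsim b$ for all
$\e>0$. In that case, for each $\e>0$, there are $\delta>0$ with
$(a-\e)_+\precsim(b-\delta)_+$ and $v\in\overline{bM}$ with $v^*v=(a-\e)_+$. If
$x=x^*\leq b+c$, then $x_+\precsim b\oplus c$. For any $y$ one has
$(y^*y-\e)_+\sim(yy^*-\e)_+$.
\item[(F2)] Ranks are lower semicontinuous. If $d(b)>r$ for a constant $r$, then
$d((b-\delta)_+)>r+\delta$ for all small $\delta>0$, by compactness of $\T(D)$.
\item[(F3)] Let $s\in\her(b)_+$ and $\delta>0$. Put $u=(\delta-s)_+$ and $b'=ubu$.
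Then $b'$ lies in $\her(b)$, is orthogonal to $(s-\delta)_+$, and satisfies
$b\precsim b'\oplus s$. (Indeed, $\delta^2b\leq 2b'+2(\delta-u)b(\delta-u)$ and
$\delta-u\sim s$.)
\end{enumerate}

We will also need complements of elements which do not lie in $\her(b)$.

\begin{lms}\label{avoid}
Let $b\in M_+$, $y_1,\ldots,y_l\in M$ and $\e>0$. There is $b'\in\her(b)_+$ such
that $d(b')\geq d(b)-\sum_i d(y_i^*y_i)$, and such that
$\|y_i^*v\|\leq\e\|v\|$ for all $i$ and all $v\in\overline{b'M}$.
\end{lms}

\begin{proof}
Put
\[
r=\sum_iy_iy_i^*,\quad r'=\e^{-2}b^{1/2}rb^{1/2},\quad c=(b-r')_+,\quad
b'=b^{1/2}cb^{1/2}.
\]
Since $c\in\her(b)$, the elements $(b+1/j)^{-1/2}b'(b+1/j)^{-1/2}$ converge to
$c$, so $c\precsim b'$. As $b\leq c+r'$, we get $b\precsim b'\oplus r$, which
gives the rank estimate. Next, $c(b-r')c=c^3\geq0$. For $v=b^{1/2}cz$ with
$z\in M$ we therefore have
\[
v^*rv=\e^2z^*cr'cz\leq\e^2z^*cbcz=\e^2v^*v.
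\]
Every element of $\overline{b'M}$ is a limit of such $v$.
\end{proof}

\begin{dfs}\label{small}
Say that $D$ has small full elements if for every $\gamma>0$ there is a full
$z\in D_+$ with $d(z)\leq\gamma$. Let $\rho(D)\in[0,\infty]$ be the infimum of
those $g>0$ for which there exists $\gamma>0$ such that, for
$k,c\in\M_\infty(D)_+$,
\begin{equation}\label{rho}
d(k)\leq\gamma\ \text{ and }\ d(c)\geq g\quad\Longrightarrow\quad k\precsim c.
\end{equation}
\end{dfs}

\noindent
Clearly $\rho(D)\leq\rc(D)$. By Glimm's lemma (\cite[Proposition 3.10]{RR}), $D$
has small full elements if it contains a simple infinite-dimensional
$C^*$-algebra unitally. An algebra with small full elements has no
finite-dimensional representations, so each tracial GNS closure $\pi_\tau(M)''$ is
of type $\mathrm{II}_1$.

To see what to expect, let $X$ be a closed manifold and $D=\M_N(\mathrm{C}(X))$.
Take two vector bundles on $X$ whose fibre dimensions differ by $gN$. A generic
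morphism from the smaller to the larger has nullity $j$ on a set of codimension
$2j(j+gN)$. Its nullity is thus everywhere at most $\drr(D)/2g$. The same estimate
holds abstractly.

\begin{thms}\label{gp}
Let $D$ be separable with small full elements. Then $\rc(D)=\rho(D)$. Suppose that
this number is finite. Let $a,b\in M_+$ and $g>0$ satisfy $\|a\|\leq1$ and
$d(a)+g\leq d(b)$. For $x$ in the Banach space $E=\overline{bMa}$, put
\[
h_x=x^*x+1-a.
\]
Then there is a dense $G_\delta$ set of $x\in E$ such that:
\begin{enumerate}
\item[(i)] $\pi_\tau(h_x)$ is injective for every $\tau\in\T(D)$;
\item[(ii)] $\dim\ker\pi(h_x)\leq\rc(D)/g$ for every irreducible representation
$\pi$ of $M$.
\end{enumerate}
\end{thms}

\noindent
The kernel of $\pi(h_x)$ consists of the vectors fixed by $\pi(a)$ and annihilated
by $\pi(x)$. When $a$ is a projection, it is the kernel of $\pi(x)$ on the range
of $\pi(a)$.

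\begin{proof}
We may assume that $\rho(D)<\infty$. We first prove (i) and (ii) with $\rho(D)$ in
place of $\rc(D)$. All representations are unital.

For an $m$-tuple $w=(w_1,\ldots,w_m)$ of contractions in $M$, let $C_w$ be the set
of $x\in E$ for which there are a representation $\pi$ and unit vectors
$\xi_1,\ldots,\xi_m\in\ker\pi(h_x)$ with
\begin{equation}\label{config}
\|\pi(w_i)\xi_j-\delta_{ij}\xi_1\|\leq\frac{1}{2m^2},\qquad 1\leq i,j\leq m.
\end{equation}
Taking ultraproducts of representations shows that $C_w$ is closed. Fix a
countable dense set of such $m$-tuples, and let $G_m$ be the complement in $E$ of
the union of the corresponding sets $C_w$.

If $x\in G_m$ and $\pi$ is any representation, then
\begin{equation}\label{nounits}
\parbox{0.82\textwidth}{the kernel projection of $\pi(h_x)$ does not dominate $m$
nonzero, orthogonal and equivalent projections of $\pi(M)''$.}
\end{equation}
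Otherwise choose matrix units $e_{ij}$ under the kernel projection and a unit
vector $\xi_1$ in the range of $e_{11}$, and put $\xi_j=e_{j1}\xi_1$. Then
$e_{1i}\xi_j=\delta_{ij}\xi_1$, and Kaplansky's density theorem gives a tuple in
our dense set which satisfies (\ref{config}).

\vspace{1mm}
\noindent
{\it Claim. Let $x\in E$, $\delta>0$ and $k=(1-h_x/\delta)_+$. Suppose that
$k\precsim c^{\oplus m}$ whenever $d(c)\geq g$. Then $x$ is not an interior point
of $C_w$ for any $m$-tuple $w$.}
\vspace{1mm}

Let $\e>0$ satisfy $(m+1)^2\e^2\leq\delta/4$. Put $x_0=f(xx^*)x$, where
$f(t)=(1-\e/\sqrt t)_+$ and $f(0)=0$. Then $x_0\in E$ and $\|x-x_0\|\leq\e$. Put
$u=(\e^2-xx^*)_+$ and $c=ubu\in\her(b)$. We have $cx_0=0$, and (F3) gives
\[
d(c)\geq d(b)-d(xx^*)\geq d(b)-d(a)\geq g.
\]
By hypothesis and (F1), there are contractions $v_1,\ldots,v_m\in\overline{cM}$
such that $\sum_iv_i^*v_i=(k-1/4)_+$. Define
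\[
v=\sum_{i=1}^m v_iw_ia\in E,\qquad x'=x_0+\e v.
\]
Then $\|x-x'\|\leq(m+1)\e$. Since $\e$ may be taken arbitrarily small, it suffices
to show that $x'\notin C_w$.

Suppose that $\pi$ and $\xi_1,\ldots,\xi_m$ witness $x'\in C_w$, and omit $\pi$
from the notation. Then $a\xi_j=\xi_j$ and $x'\xi_j=0$. As $x_0^*v=0$, it follows
that $\sum_iv_iw_i\xi_j=0$. By (\ref{config}), $\|v_j\xi_1\|\leq1/(2m)$ for each
$j$, whence
\[
\langle k\xi_1,\xi_1\rangle\leq\frac14+\sum_j\|v_j\xi_1\|^2\leq\frac12.
\]
On the other hand,
$\langle h_x\xi_1,\xi_1\rangle=\|(x-x')\xi_1\|^2\leq\delta/4$, so
$\langle k\xi_1,\xi_1\rangle\geq3/4$. This contradiction proves the claim.

We apply the claim twice. Choose $g_0>\rho(D)$ and a corresponding $\gamma$ as in
(\ref{rho}). Choose a full $z$ with $d(z)\leq\gamma$, and $l$ with
$1_M\precsim z^{\oplus l}$. If $m_0=l\lceil g_0/g\rceil$, then
$1_M\precsim c^{\oplus m_0}$ whenever $d(c)\geq g$. So for $m=m_0$ the claim
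applies to every $x\in E$, and $G_{m_0}$ is a dense $G_\delta$ by Baire's theorem.
A nonzero projection in a type $\mathrm{II}_1$ algebra splits into $m_0$
equivalent parts. Hence (\ref{nounits}) gives (i) for all $x\in G_{m_0}$.

Now let $m=\lfloor\rho(D)/g\rfloor+1$. Since $mg>\rho(D)$, there is $\gamma'>0$
such that $d(k)\leq\gamma'$ and $d(c)\geq g$ imply $k\precsim c^{\oplus m}$. Let
$x\in G_{m_0}$. By (i) and Dini's theorem, the right hand side of
\[
d_\tau\big((1-h_x/\delta)_+\big)\leq2\tau\big((1-h_x/(2\delta))_+\big)
\]
tends to zero uniformly on $\T(D)$ as $\delta\to0$. The claim therefore applies to
$x$ and this $m$. For an $m$-tuple $w$, the interior of $C_w$ thus misses the
dense set $G_{m_0}$, and so is empty. It follows that $G_m\cap G_{m_0}$ is a dense
$G_\delta$. For its elements, (\ref{nounits}) gives
$\dim\ker\pi(h_x)\leq m-1\leq\rho(D)/g$ whenever $\pi$ is irreducible.

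It remains to show that $\rc(D)\leq\rho(D)$. Let $g>\rho(D)$, let
$d(y)+g<d(b)$, and let $\e>0$. Apply what we have proved to $a=\min(y/\e,1)$. We
obtain $x$ such that $h_x$ is injective in every irreducible representation. No
pure state vanishes on $h_x$, so $h_x$ is invertible. With $y'=(y-\e)_+$ we have
$(1-a)y'=0$, and so
\[
y'\sim y'h_xy'=y'x^*xy'\precsim b.
\]
Thus $y\precsim b$, as required.
\end{proof}

The last paragraph also shows that no smaller constant can replace $\rc(D)$ in
(ii). We record a consequence of (i) for use in section 4.

\begin{cors}\label{embed}
Let $D$ be separable with small full elements and $\rc(D)<\infty$. Let
$z,b\in D_+$ satisfy $d(z)+g\leq d(b)$ for some $g>0$, and let $\e>0$. Then there
is $v\in\overline{bD}$ such that $v^*v\leq z$ and $\tau(z-v^*v)<2\e$ for all
$\tau\in\T(D)$.
\end{cors}

\begin{proof}
Take $x$ as in Theorem \ref{gp} for $a=\min(z/\e,1)$. Put $z'=(z-\e)_+$ and
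$y=xz'$. Since $az'=z'$, part (i) shows that $\pi_\tau(y)$ and $\pi_\tau(z')$ have
the same kernel. Put $v_j=y(y^*y+1/j)^{-1/2}(z')^{1/2}$. Then $v_j^*v_j\leq z'$,
and $\tau(v_j^*v_j)$ increases to $\tau(z')$. The convergence is uniform by Dini's
theorem, so we may take $v=v_j$ for large $j$.
\end{proof}

\section{Nonstable $\mathrm{K}$-theory}

The equality $\rc=\rho$ says that comparison need only be tested on elements of
very small rank. For these, finitely many parameters can be added at no cost.

\begin{props}\label{cube}
Let $A$ be separable and unital with small full elements, and let $X=[0,1]^l$.
Then $\rc(\mathrm{C}(X,A))\leq\rc(A)$.
\end{props}

\begin{proof}
Put $D=\mathrm{C}(X,A)$ and $N=3^l$. Let $g>\rc(A)$, and choose $\gamma>0$ with
$\rc(A)+(N+2)\gamma<g$. By Theorem \ref{gp} it is enough to verify (\ref{rho})
in $D$.

Let $k,c\in\M_n(D)$ be positive contractions with $d(k)\leq\gamma$ and
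$d(c)\geq g$. By (F2) there is $\delta>0$ such that $c'=(c-\delta)_+$ has
$d(c')\geq g-\gamma$. Put $e=\min(c/\delta,1)$, so that $ec'=c'$ and $e\sim c$.

Let $\e>0$. Products of tent functions on a fine grid give a finite partition of
unity $(f_\alpha)$ on $X$ with two properties: $k$ and $e$ vary by less than $\e$
on each support, and for each $\alpha$ there are at most $N$ indices $\beta$ with
$f_\alpha f_\beta\neq0$. Pick $t_\alpha$ in the support of $f_\alpha$. We choose
elements $v_\alpha\in\overline{c'(t_\alpha)\M_n(A)}$ one at a time so that
\[
v_\alpha^*v_\alpha=(k(t_\alpha)-\e)_+,\qquad
\|v_\beta^*v_\alpha\|\leq\e\ \text{ if }\beta\neq\alpha\text{ and }
f_\alpha f_\beta\neq0.
\]
To choose $v_\alpha$, apply Lemma \ref{avoid} to $c'(t_\alpha)$ and the relevant
$v_\beta$ already chosen. The resulting element has rank at least
$g-(N+1)\gamma>\rc(A)+\gamma$. It therefore dominates $k(t_\alpha)$, and (F1)
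supplies $v_\alpha$.

Put $v=\sum_\alpha f_\alpha^{1/2}v_\alpha\in\M_n(D)$. Where $f_\alpha(t)\neq0$ we
have $\|e(t)v_\alpha-v_\alpha\|\leq\e$. Also
$(\sum_\alpha f_\alpha^{1/2})^2\leq N$. Hence $\|v^*ev-k\|\leq(2N+2)\e$. Since
$\e$ was arbitrary, $k\precsim e\sim c$.
\end{proof}

For projections $p,q\in\M_n(A)$, give
\[
V(p,q)=\{v\in\M_n(A)\mid v^*v=p,\ vv^*\leq q\}
\]
the norm topology. The passage below from density of left invertible elements to
homotopy groups follows Rieffel's method (\cite{Ri}).

\begin{thms}\label{stable}
Let $A$ be separable and unital with small full elements and $\rc(A)<\infty$. Let
$p,q\in\M_n(A)$ be projections. Then:
\begin{enumerate}
\item[(i)] if $d(q)-d(p)>\rc(A)$, then $V(p,q)$ is nonempty and weakly
contractible;
\item[(ii)] if $[p]=[q]$ in $\mathrm{K}_0A$ and $d(p)>\rc(A)$, then $p$ and $q$
are Murray--von Neumann equivalent;
\item[(iii)] if $d(p)>\rc(A)$, then the natural map
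$\pi_j(\mathrm{U}(p\M_n(A)p))\to\mathrm{K}_{j+1}A$ is an isomorphism for every
$j\geq0$;
\item[(iv)] the stable rank of $A$ is at most $\lfloor\rc(A)\rfloor+2$.
\end{enumerate}
\end{thms}

\begin{proof}
For (i), let $L$ be the open set of $x\in q\M_n(A)p$ for which $x^*x+1-p$ is
invertible. Polar decomposition gives a deformation retraction of $L$ onto
$V(p,q)$. The continuous function $d(q)-d(p)$ has a minimum $g>\rc(A)$. By
Proposition \ref{cube} and Theorem \ref{gp}, (ii), every continuous map from a
cube into $q\M_n(A)p$ is a uniform limit of continuous maps into $L$. In
particular $L\neq\emptyset$. Given a map from the boundary of a cube into $L$,
extend it to a map from the cube into $q\M_n(A)p$, and approximate the extension
by a map into $L$. If the approximation is close enough, then the linear homotopy
between the two boundary maps stays in $L$. So the given map is null-homotopic.

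For (ii), there is a projection $f$ such that $p\oplus f$ is equivalent to
$q\oplus f$. This gives two points of $V(f,p\oplus f)$ whose ranges have
complements equivalent to $p$ and to $q$, respectively. By (i) these points are
joined by a path, so the complements are equivalent.

For (iii), let $f$ be any projection. Restriction to $f$ maps the unitary group of
the corner given by $p\oplus f$ to $V(f,p\oplus f)$. Nearby points of the latter
space differ by a unitary which may be chosen continuously, and the space is
connected. This map is therefore a locally trivial bundle with fibre
$\mathrm{U}(p\M_n(A)p)$. By (i), the inclusion of the fibre is a weak homotopy
equivalence. Take $f=1_N-p$, and use
$\varinjlim_N\pi_j(\mathrm{U}(\M_N(A)))\cong\mathrm{K}_{j+1}A$.

For (iv), put $s=\lfloor\rc(A)\rfloor+2$. The density of $L$ for $p=1$ and $q=1_s$
says that left invertible columns of length $s$ are dense.
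\end{proof}

The bound in (iv) is attained. Villadsen's simple algebra of stable rank two
(\cite{V2}) has finite dimension-rank ratio, so large matrix algebras over it have
radius of comparison less than one. They still have stable rank two.

\section{Central sequences}

Throughout this section $A$ is simple, separable, unital, nuclear and
infinite-dimensional, with $\T(A)\neq\emptyset$ and $\rc(A)<\infty$. We write
$\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$. Order zero maps are completely positive and
contractive, and we use their supporting homomorphisms and functional calculus
from \cite{WZ}. A sequence of order zero maps $\phi_n:\M_k\to A$ is
\emph{central} if $\|[\phi_n(y),a]\|\to0$ for all $y\in\M_k$ and $a\in A$.

\begin{props}\label{central}
For every $k$ there is a central sequence of order zero maps $\phi_n:\M_k\to A$
such that $d(1-\phi_n(1))\to0$ uniformly on $\T(A)$.
\end{props}

The proof adapts two ideas from the proofs that injective factors are hyperfinite:
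Popa's construction by small increments (\cite{Po}), and Haagerup's use of random
sums (\cite{Ha1}). The first lemma supplies a substitute for a random sign which
works for all traces at once.

\begin{lms}\label{sign}
Let $e\in A$ be a positive contraction, $X\subseteq A$ a finite set, and $\e>0$.
There is a self-adjoint contraction $h\in\her(e)$ such that
\[
|\tau(hx)|<\e,\qquad\tau(h^2)>\tau(e)-\e,\qquad x\in X,\ \tau\in\T(A).
\]
\end{lms}

\begin{proof}
We may assume that $e\neq0$ and that the elements of $X$ are self-adjoint. Choose
$\sigma\in(0,1)$ with $(1-\sigma)^4>1-\e/2$, and put
\[
\delta=\sigma\min_\tau\tau(e)>0,\qquad\gamma=\delta/(|X|+4).
\]
Take a nonzero $y\in A_+$ with $d(y)\leq\gamma$, and write $1=\sum_ir_i^*yr_i$. As
in \cite[Lemma 2.1]{Th}, the element
$w=(1-\sigma)^4\sum_iy^{1/2}r_ier_i^*y^{1/2}$ satisfies $d(w)\leq\gamma$ and
$\tau(w)=(1-\sigma)^4\tau(e)$ for all $\tau$. Choose $L\in\mathbb{N}$ so large
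that $z=(w/2L)^{1/2}$ has norm at most $\sigma/2$. Choose $\eta>0$ with
$L\eta<\min\{\e/2,(1-\sigma)^3\delta\}$.

We construct self-adjoint contractions $0=h_0,h_1,\ldots,h_L\in\her(e)$ such that
\begin{equation}\label{induct}
|\tau(h_lx)|\leq l\eta,\qquad|\tau(h_l^2)-(l/L)\tau(w)|\leq l\eta,\qquad
x\in X,\ \tau\in\T(A).
\end{equation}
Then $h=h_L$ has the required properties.

Suppose that $h_l$ is given, with $l<L$. By (\ref{induct}),
$\tau(h_l^2)\leq(1-\sigma)^3\tau(e)$. Put $u=(1-\sigma-|h_l|)_+$ and
$b=ueu\in\her(e)$. The support projection of $e$ commutes with $u$, so the support
of $b$ is the product of the supports of $e$ and $u$. Chebyshev's inequality gives
\[
d_\tau(b)\geq d_\tau(e)-\frac{\tau(h_l^2)}{(1-\sigma)^2}\geq\sigma\tau(e)
\geq\delta.
\]

Let $\eta'\in(0,1)$. By Corollary \ref{embed} there is $v_1\in\overline{bA}$ with
$v_1^*v_1\leq z$ and $\tau(z-v_1^*v_1)<\eta'$ for all $\tau$. Apply Lemma
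\ref{avoid}, with tolerance $\eta'$, to $b$ and the elements $xv_1$ for
$x\in X'=X\cup\{1,h_l\}$. We obtain $b'\in\her(b)_+$ with $d(b')\geq2\gamma$.
Corollary \ref{embed} now gives $v_2\in\overline{b'A}$ with $v_2^*v_2\leq z$ and
$\tau(z-v_2^*v_2)<\eta'$ for all $\tau$. By construction,
$\|v_1^*xv_2\|\leq\eta'$ for $x\in X'$.

Put $t=v_1v_2^*+v_2v_1^*\in\her(b)$ and $h_{l+1}=h_l+t$. Then
$|\tau(tx)|\leq2\eta'$ for $x\in X'$, and
\[
\tau(t^2)=2\tau(v_1^*v_1v_2^*v_2)+2\,\mathrm{Re}\,\tau((v_1^*v_2)^2)
\]
is within $6\eta'$ of $2\tau(z^2)=\tau(w)/L$. So (\ref{induct}) holds for $l+1$ if
$10\eta'\leq\eta$. Finally, $\|t\|\leq\sigma$, and $t$ is supported under the
spectral projection of $|h_l|$ for $[0,1-\sigma)$. Hence $\|h_{l+1}\|\leq1$.
\end{proof}

\begin{lms}\label{gauss}
Let $F\subseteq A$ be finite and $\e>0$. There is a self-adjoint $s\in A$ such
that, for all $a\in F$ and $\tau\in\T(A)$,
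\[
\|[s,a]\|_{2,\tau}<\e,\quad|\tau(sa)|<\e,\quad|\tau(s^2a)-\tau(a)|<\e,\quad
\tau(s^4)\leq20.
\]
\end{lms}

\begin{proof}
We may assume that $F$ consists of self-adjoint contractions and contains $1$. Let
$\eta>0$.

Fix $\sigma\in\T(A)$. The algebra $\pi_\sigma(A)''$ is injective, and so
hyperfinite by Connes' theorem (\cite{Co}). Choose a unital finite-dimensional
subalgebra $C$ of it containing self-adjoint contractions $c_a$ close to
$\pi_\sigma(a)$ in $\|\cdot\|_{2,\sigma}$, for $a\in F$. By
\cite[Lemma 1.1]{HKW}, the inclusion of $C$ is a pointwise $*$-strong limit of
maps $\pi_\sigma\circ\phi$ with $\phi:C\to A$ of order zero. For such a $\phi$,
put $\phi'=f_1(\phi)$ and $\psi=f_2(\phi)$, where $f_1(t)=\min(2t,1)$ and
$f_2(t)=(2t-1)_+$. If the approximations are close enough, then the positive
element
\[
w_\sigma=1-\psi(1)+\sum_{a\in F}(a-\phi'(c_a))^2
\]
satisfies $\sigma(w_\sigma)<\eta$.

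We claim that for every finite $X\subseteq A$ and $\eta'>0$ there is a
self-adjoint contraction $H\in A$ such that, for \emph{all} $\tau\in\T(A)$,
$x\in X$ and $a\in F$,
\begin{equation}\label{H}
|\tau(Hx)|<\eta',\qquad\tau(1-H^2)<\tau(w_\sigma)+\eta',\qquad
\|[H,a]\|_{2,\tau}^2\leq4\tau(w_\sigma).
\end{equation}
Let $(e^l_{ij})$ be matrix units for the $l$th summand $\M_{n_l}$ of $C$. Given
self-adjoint contractions $h_l\in\her(\psi(e^l_{11}))$, put
\[
H=\sum_{l,i}\phi'(e^l_{i1})h_l\phi'(e^l_{1i}).
\]
Since $f_1f_2=f_2$, the map $\phi'$ acts on $\her(\psi(1))$ as the supporting
homomorphism of $\phi$ does. So $H$ is a self-adjoint contraction commuting with
$\phi'(C)$, which gives the third estimate. Moreover,
\[
\tau(H^2)=\sum_ln_l\tau(h_l^2),\qquad
\tau(Hx)=\sum_l\tau\Big(h_l\sum_i\phi'(e^l_{1i})x\phi'(e^l_{i1})\Big).
\]
Choosing the $h_l$ by Lemma \ref{sign} gives the first two estimates.

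There are traces $\sigma_1,\ldots,\sigma_J$ and weights $\lambda_j>0$ with sum one
such that
\begin{equation}\label{minimax}
\sum_j\lambda_j\tau(w_{\sigma_j})<\eta,\qquad\tau\in\T(A).
\end{equation}
If not, the Hahn--Banach theorem would give a probability measure on $\T(A)$
against which each function $\tau\mapsto\tau(w_\sigma)$ has integral at least
$\eta$. Its barycentre $\sigma$ would then satisfy $\sigma(w_\sigma)\geq\eta$.

Put $s_0=0$ and $s_j=s_{j-1}+\lambda_j^{1/2}H_j$. Here $H_j$ is chosen after
$S=s_{j-1}$, and satisfies (\ref{H}) for $\sigma_j$ and the finite set
\[
X=\{\,a,\ Sa+aS,\ [a,[S,a]^*],\ S^3\mid a\in F\,\}.
\]
In each of the following expansions, the term linear in $H_j$ is a multiple of
$\tau(H_jx)$, or of its real part, for some $x\in X$. So up to errors which we may
make as small as we please, uniformly in $\tau$, we have
\begin{align*}
\tau(s_ja)&\approx\tau(Sa),\\
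\tau(s_j^2a)&\approx\tau(S^2a)+\lambda_j\tau(H_j^2a),\\
\|[s_j,a]\|_{2,\tau}^2&\approx\|[S,a]\|_{2,\tau}^2
+\lambda_j\|[H_j,a]\|_{2,\tau}^2,\\
\tau(s_j^4)&\approx\tau(S^4)+\lambda_j\tau(4S^2H_j^2+2SH_jSH_j)
+4\lambda_j^{3/2}\tau(SH_j^3)+\lambda_j^2\tau(H_j^4).
\end{align*}
The second line, with $a=1$, lets us keep $\tau(s_j^2)\leq2$. The increment in the
last line is then at most $(12+4\sqrt2+1)\lambda_j<19\lambda_j$. Put $s=s_J$ and
sum over $j$. If the errors are small enough, (\ref{H}) and (\ref{minimax}) give
\[
|\tau(sa)|<\eta,\quad|\tau(s^2a)-\tau(a)|<2\eta,\quad
\|[s,a]\|_{2,\tau}^2<5\eta,\quad\tau(s^4)\leq20.
\]
Since $\eta$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{central}]
Fix a free ultrafilter $\omega$. Let $A^\omega$ be the quotient of
$\ell^\infty(A)$ by the sequences with
$\lim_\omega\sup_\tau\|a_n\|_{2,\tau}=0$. A \emph{limit trace} on $A^\omega$ is
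one of the form $(a_n)\mapsto\lim_\omega\tau_n(a_n)$ with $\tau_n\in\T(A)$.

For $s$ as in Lemma \ref{gauss} and $t\in\mathbb{R}$ we have
$\|[e^{its},a]\|_{2,\tau}\leq|t|\,\|[s,a]\|_{2,\tau}$ and
\[
\tau\big(|e^{its}-1-its+t^2s^2/2|\big)\leq|t|^3\,20^{3/4}/6\leq2|t|^3.
\]
Let $\theta>0$, and let $S\subseteq A^\omega$ be a separable $C^*$-subalgebra.
Apply the lemma in each coordinate to representatives of a dense sequence in $S$,
with tolerances tending to zero. We obtain a unitary
$u=(e^{i\theta s_n})\in A^\omega\cap S'$ such that
\[
|\tau(u^ma)-(1-m^2\theta^2/2)\tau(a)|\leq2|m\theta|^3\|a\|
\]
for all $a\in S$, all $m\in\mathbb{Z}$ and all limit traces $\tau$. Choose
$u_1,\ldots,u_N$ in this way, with $S=C^*(A,u_1,\ldots,u_{j-1})$ at step $j$.
These unitaries commute. Their product $v$ lies in $A^\omega\cap A'$, and summing
a geometric series gives
\[
|\tau(v^ma)|\leq\big((1-m^2\theta^2/2)^N+4|m|\theta\big)\|a\|,\qquad
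a\in A,\ 0<|m|\theta\leq1.
\]
For any finite set of nonzero $m$, the right hand side is small if $\theta$ is
small and $N$ is then taken large. A diagonal argument (\cite[Lemma 3.1]{KR})
yields a unitary $u\in A^\omega\cap A'$ with $\tau(u^ma)=0$ for all $m\neq0$, all
$a\in A$ and all limit traces. Thus $\tau(f(u)a)=\tau(a)\int f$ for
$f\in\mathrm{C}(\mathbb{T})$, the integral being against Haar measure.

Approximate the indicator functions of $k$ equal arcs in $L^2(\mathbb{T})$ by
orthogonal positive contractions in $\mathrm{C}(\mathbb{T})$. A second diagonal
argument gives projections $p_1,\ldots,p_k\in A^\omega\cap A'$ with sum one such
that $\tau(p_ia)=\tau(a)/k$ for $a\in A$ and all limit traces. This is uniform
property $\Gamma$.

By \cite[Theorem 4.6]{CETW}, a separable unital nuclear algebra with uniform
property $\Gamma$ and no finite-dimensional quotients is uniformly McDuff: each
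$\M_k$ embeds unitally into $A^\omega\cap A'$. The norm central sequence algebra
maps onto $A^\omega\cap A'$ (\cite[Section 4]{KR}), and order zero maps on $\M_k$
lift along quotient maps. Passing to a subsequence, we obtain a central sequence
of order zero maps $\psi_n:\M_k\to A$ with $\sup_\tau\tau(1-\psi_n(1))\to0$. Put
$\phi_n=f_1(\psi_n)$, where $f_1(t)=\min(2t,1)$. This sequence is again central,
and $d_\tau(1-\phi_n(1))\leq2\tau(1-\psi_n(1))$.
\end{proof}

\section{Tensor products}

Hirshberg and Orovitz call a unital algebra $D\neq\mathbb{C}$ \emph{tracially
$\Z$-absorbing} if, for every $k$ and every nonzero $y\in D_+$, there are order
zero maps $\phi:\M_k\to D$ with $1-\phi(1)\precsim y$ which commute arbitrarily
well with any given finite set. They prove that a simple, separable and nuclear
algebra with this property is $\Z$-stable (\cite[Theorem 4.1]{HO}). The defects in
Proposition \ref{central} have small rank, but they need not be small in the Cuntz
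semigroup of $A$. A second tensor factor makes them so.

\begin{thms}\label{zstable}
Let $A$ and $B$ be simple, separable, unital and infinite-dimensional. Suppose
that $A$ is nuclear, with $\T(A)\neq\emptyset$ and $\rc(A)<\infty$. Then
$A\otimes B$ is tracially $\Z$-absorbing. If $B$ is nuclear, then $A\otimes B$ is
$\Z$-stable.
\end{thms}

\begin{proof}
Let $y\in(A\otimes B)_+$ be nonzero. By Kirchberg's slice lemma
(\cite[Lemma 4.1.9]{R2}), there are nonzero $a\in A_+$ and $b\in B_+$ with
$a\otimes b\precsim y$. The function $d(a)$ has a positive minimum, so we may
choose $m$ with $m\,d(a)>\rc(A)+2$. Glimm's lemma gives a nonzero $b'\in B_+$ with
$(b')^{\oplus m}\precsim b$. By simplicity, $1_B\precsim(b')^{\oplus L}$ for some
$L$.

Take $\phi_n:\M_k\to A$ from Proposition \ref{central}, and put
$e_n=1-\phi_n(1)$. For large $n$ we have $d(e_n)\leq1/L$, and so
$e_n^{\oplus L}\precsim a^{\oplus m}$. Then
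\[
e_n\otimes1_B\precsim e_n^{\oplus L}\otimes b'\precsim a^{\oplus m}\otimes b'
\precsim a\otimes b\precsim y.
\]
The maps $\phi_n(\cdot)\otimes1_B$ form a central sequence in $A\otimes B$, and
the theorem follows.
\end{proof}

\noindent
The theorem applies when $A$ is any simple, unital, infinite-dimensional AH
algebra of flat dimension growth. By \cite{Ni}, it also applies to the crossed
product of a free minimal $\mathbb{Z}^l$-action of finite mean dimension. Nothing
is assumed about comparison in $B$.

We turn to second factors which need not be simple. For $\e>0$, a positive
contraction $h\in A$, and $x\in\M_N(A\otimes B)_+$, put
\[
x[h,\e]=\big(h(x-\e)_+h-\e\big)_+,
\]
where $h$ acts diagonally as $h\otimes1_B$. This operation respects direct sums.
With $y=(x-\e)_+$ we have $y=y^{1/2}h^2y^{1/2}+y^{1/2}(1-h^2)y^{1/2}$, so (F1)
gives
\begin{equation}\label{defect}
(x-2\e)_+\precsim x[h,\e]\oplus\big((1-h)^{\oplus N}\otimes1_B\big).
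\end{equation}

\begin{lms}\label{divide}
Let $A$ be simple, separable, unital and nuclear with $\T(A)\neq\emptyset$. Let
$B$ be unital and exact, with a tracial state on each nonzero quotient. Let
$x,b\in\M_N(A\otimes B)_+$ satisfy $d(x)<d(b)$, and let $\e>0$. Then there is $k$
such that, for every central sequence of order zero maps $\phi_n:\M_k\to A$, one
has $x[\phi_n(1),\e]\precsim b$ for all large $n$.
\end{lms}

\begin{proof}
Put $D=A\otimes B$ and $y=(x-\e)_+$. Each nonzero quotient of $D$ has the form
$A\otimes(B/I)$, and so has a tracial state. Since $d(b)>0$, the element $b$ is
full.

Let $f$ be a state on the Cuntz semigroup $W(D)$, normalised at the unit. Its
lower semicontinuous regularisation is $d_\tau$ for a quasitrace $\tau$
(\cite{BH}, \cite{R1}), and $\tau$ is a trace by \cite{Ha2}. Hence
\[
f(y)\leq d_\tau(x)<d_\tau(b)\leq f(b).
\]
Strict inequality at every state, together with fullness of $b$, implies that
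$y^{\oplus k}\precsim b^{\oplus k}$ for some $k$ (\cite[Proposition 2.1]{OPR}).
Choose $r=\sum e_{ij}\otimes r_{ij}\in\M_k\otimes\M_N(D)$ with
$\|r^*(1\otimes b)r-1\otimes y\|<\e$.

A central sequence $(\phi_n)$ induces a $*$-homomorphism from
$\mathrm{C}_0(0,1]\otimes\M_k\otimes\M_N(D)$ into the sequence algebra of
$\M_N(D)$. It sends $\mathrm{id}\otimes r$ to the class of
$R_n=\sum\phi_n(e_{ij})r_{ij}$. Therefore
\[
\limsup_n\|R_n^*bR_n-\phi_n(1)y\phi_n(1)\|<\e,
\]
and the lemma follows from (F1).
\end{proof}

We will use Thiel's theorem (\cite[Theorem 2.3]{Th}) that, in a simple unital
infinite-dimensional algebra with a trace, every strictly positive continuous
affine function on the trace space is a uniform limit of ranks. We need it only
for constant functions.

\begin{thms}\label{formula}
Let $A$ be simple, separable, unital, nuclear and infinite-dimensional, with
$\T(A)\neq\emptyset$ and $\rc(A)<\infty$. Let $B$ be separable, unital and exact,
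with a tracial state on each nonzero quotient. Let $\mu(B)$ be the least dimension
of a nonzero representation of $B$. Then
\[
\rc(A\otimes B)=\rc(A)/\mu(B).
\]
In particular, $\rc(A\otimes B)=0$ if $B$ has no finite-dimensional
representations.
\end{thms}

\begin{proof}
Put $D=A\otimes B$. For the upper bound, fix an integer $m$ with
$1\leq m\leq\mu(B)$, and let $r>\rc(A)/m$. We show that $\rc(D)\leq r$.

By Glimm's lemma, no irreducible representation of $B$ annihilates every
$y\in B_+$ with $y^{\oplus m}\precsim1_B$. So there are $y_1,\ldots,y_L\in B_+$
with
\begin{equation}\label{weakdiv}
y_i^{\oplus m}\precsim1_B,\qquad1_B\precsim y_1\oplus\cdots\oplus y_L.
\end{equation}
Choose $\gamma>0$ with $m(r-3\gamma)>\rc(A)+\gamma$. By Thiel's theorem there is
$c\in\M_\infty(A)_+$ with $r-\gamma<d(c)<r$.

Let $a,b\in\M_N(D)_+$ satisfy $d(a)+r<d(b)$, where $N$ is large enough that
$c\in\M_N(A)$. Let $\e>0$ be so small that $d((c-2\e)_+)>r-\gamma$. Apply Lemma
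\ref{divide} to $x=a\oplus(c\otimes1_B)$, with a central sequence from Proposition
\ref{central}. We obtain a positive contraction $h\in A$ such that, writing
$e=(1-h)^{\oplus N}$ and $c_0=c[h,\e]$,
\[
a[h,\e]\oplus(c_0\otimes1_B)\precsim b,\qquad d(e)\leq\gamma/(mL).
\]
By (\ref{defect}), $(a-2\e)_+\precsim a[h,\e]\oplus(e\otimes1_B)$ and
$d(c_0)\geq r-2\gamma$. It is thus enough to prove that
\begin{equation}\label{absorb}
e\otimes1_B\precsim c_0\otimes1_B,
\end{equation}
for then $(a-2\e)_+\precsim b$ for all small $\e$.

Let $\eta>0$ and $e'=(e-2\eta)_+$. We find $s_i,c_i\in\M_N(A)_+$, for
$1\leq i\leq L$, such that
\[
e'\precsim s_i^{\oplus m},\qquad s_i\oplus c_i\precsim c_{i-1},\qquad
d(c_i)\geq d(c_{i-1})-\gamma/L.
\]
Given $c_{i-1}$, we have $d(c_{i-1})\geq r-3\gamma$, and so
$e\precsim c_{i-1}^{\oplus m}$ by the choice of $\gamma$. Write
$(e-\eta)_+=\sum_{j=1}^mv_j^*v_j$ with $v_j\in\overline{c_{i-1}\M_N(A)}$, and put
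$s=\sum_jv_jv_j^*\in\her(c_{i-1})$. Then $d(s)\leq m\,d(e)\leq\gamma/L$ and
$(e-\eta)_+\precsim s^{\oplus m}$. By (F1) there is $\delta>0$ such that
$s_i=(s-\delta)_+$ satisfies $e'\precsim s_i^{\oplus m}$. Now (F3) supplies $c_i$.
Using (\ref{weakdiv}), we get
\[
e'\otimes1_B\precsim\bigoplus_ie'\otimes y_i
\precsim\bigoplus_is_i\otimes y_i^{\oplus m}
\precsim\Big(\bigoplus_is_i\Big)\otimes1_B\precsim c_0\otimes1_B.
\]
This proves (\ref{absorb}), and with it the upper bound.

For the lower bound we may assume that $\mu=\mu(B)$ is finite. Then
$\M_\mu(A)\cong D/I$ for some ideal $I$, and $\rc(\M_\mu(A))=\rc(A)/\mu$ by
rescaling traces. It remains to see that $\rc(D/I)\leq\rc(D)$
(cf. \cite{BRTTW}). Let $r>\rc(D)$, and let $a,b\in\M_N(D/I)_+$ satisfy
$d(a)+r<d(b)$. Choose positive lifts $\tilde a$ and $\tilde b$, a strictly
positive element $z$ of $I$, and an integer $K>N+r$. Every tracial state on $D$ is
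a convex combination of tracial states which either vanish on $I$ or give $z$ rank
one. So $d(\tilde a)+r<d(\tilde b\oplus z^{\oplus K})$, whence
$\tilde a\precsim\tilde b\oplus z^{\oplus K}$. Passing to the quotient gives
$a\precsim b$.
\end{proof}

\section{Measuring the failure of $\Z$-stability}

The definition of Hirshberg and Orovitz has a version with a real parameter.

\begin{dfs}
Let $A$ be separable and unital with $\T(A)\neq\emptyset$, and let
$0\leq r<\infty$. Say that $A$ is $r$-tracially $\Z$-absorbing if, for all
$k,N\in\mathbb{N}$ and every $c\in\M_\infty(A)_+$ with $d(c)>r$, there is a
central sequence of order zero maps $\phi_n:\M_k\to A$ such that
$(1-\phi_n(1))^{\oplus N}\precsim c$ for all $n$.
\end{dfs}

\begin{thms}\label{qtw}
Let $A$ be simple, separable, unital, nuclear and infinite-dimensional, with
$\T(A)\neq\emptyset$. Then $A$ is $r$-tracially $\Z$-absorbing if and only if
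$\rc(A)\leq r$.
\end{thms}

\begin{proof}
Suppose that $\rc(A)\leq r$ and $d(c)>r$. The minimum of $d(c)$ exceeds $r$, so a
tail of the sequence in Proposition \ref{central} has the required property.

Conversely, suppose that $A$ is $r$-tracially $\Z$-absorbing. Fixing $c$ and
taking $N$ large shows that there are central sequences whose defects have rank as
small as we please. Let $r'>r$, and let $d(a)+r'<d(b)$. By Thiel's theorem there
are $c,z\in\M_\infty(A)_+$ with
\[
r<d(c)<(r+r')/2,\qquad0<d(z)<(r'-r)/2.
\]
Say that $a,c,z\in\M_N(A)$. For every small $\e>0$, (F2) gives $\delta>0$ with
$d((c-2\e)_+)>r+\delta$ and $d((z-2\e)_+)>2\delta$. Lemma \ref{divide}, with
$B=\mathbb{C}$, gives a positive contraction $h$ such that
\[
a[h,\e]\oplus z[h,\e]\oplus c[h,\e]\precsim b,
\]
and such that $e=(1-h)^{\oplus N}$ has $d(e)\leq\delta$. By (\ref{defect}), we
have $d(z[h,\e])>d(e)$ and $d(c[h,\e])>r$.

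Let $\eta>0$. Apply Lemma \ref{divide} again, now to $e$ and $z[h,\e]$ with
tolerance $\eta$. Use a central sequence with
$(1-\phi_n(1))^{\oplus N}\precsim c[h,\e]$, which exists by hypothesis. Then
(\ref{defect}) gives $(e-2\eta)_+\precsim z[h,\e]\oplus c[h,\e]$. Since $\eta$ was
arbitrary,
\[
(a-2\e)_+\precsim a[h,\e]\oplus e\precsim a[h,\e]\oplus z[h,\e]\oplus c[h,\e]
\precsim b.
\]
Thus $a\precsim b$, and $\rc(A)\leq r'$ for every $r'>r$.
\end{proof}

For $r=0$, Theorem \ref{qtw} and \cite[Theorem 4.1]{HO} recover, for unital
algebras with a trace, the theorem of \cite{OA1}, \cite{OA2}, \cite{Th} and
\cite{E} that strict comparison implies $\Z$-stability.

The results above show that the consequences of a finite dimension-rank ratio
recalled in the introduction already follow from a finite radius of comparison.
Our methods do not produce homogeneous subalgebras, and so they leave open the
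most literal form of the thesis of \cite{T1}.

\begin{qus}
Is $\drr(A)=2\,\rc(A)$ for every simple unital AH algebra $A$?
\end{qus}

\begin{thebibliography}{BRTTW}

\bibitem[AA]{AA} M. B. Asadi and M. A. Asadi-Vasfi, \emph{The radius of comparison
of the tensor product of a $C^*$-algebra with $C(X)$}, J. Operator Theory
\textbf{86} (2021).

\bibitem[BH]{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and
traces on $C^*$-algebras}, J. Funct. Anal. \textbf{45} (1982).

\bibitem[BRTTW]{BRTTW} B. Blackadar, L. Robert, A. Tikuisis, A. S. Toms and
W. Winter, \emph{An algebraic approach to the radius of comparison}, Trans. Amer.
Math. Soc. \textbf{364} (2012).

\bibitem[CETW]{CETW} J. Castillejos, S. Evington, A. Tikuisis and S. White,
\emph{Uniform property $\Gamma$}, Int. Math. Res. Not. (2022).

\bibitem[Co]{Co} A. Connes, \emph{Classification of injective factors}, Ann. of
Math. \textbf{104} (1976).

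\bibitem[E+]{E} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and
S. White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

\bibitem[Ha1]{Ha1} U. Haagerup, \emph{A new proof of the equivalence of
injectivity and hyperfiniteness for factors on a separable Hilbert space},
J. Funct. Anal. \textbf{62} (1985).

\bibitem[Ha2]{Ha2} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are
traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem[HKW]{HKW} I. Hirshberg, E. Kirchberg and S. White, \emph{Decomposable
approximations of nuclear $C^*$-algebras}, Adv. Math. \textbf{230} (2012).

\bibitem[HO]{HO} I. Hirshberg and J. Orovitz, \emph{Tracially
$\mathcal{Z}$-absorbing $C^*$-algebras}, J. Funct. Anal. \textbf{265} (2013).

\bibitem[KT]{KT} E. Kessinger and A. S. Toms, \emph{Subquadratic growth and
uniform property $\Gamma$}, arXiv:2607.23817.

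\bibitem[KR]{KR} E. Kirchberg and M. R{\o}rdam, \emph{Central sequence
$C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew.
Math. \textbf{695} (2014).

\bibitem[Ni]{Ni} Z. Niu, \emph{Comparison radius and mean topological dimension:
$\mathbb{Z}^d$-actions}, Canad. J. Math. \textbf{76} (2024).

\bibitem[OA1]{OA1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption},
preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Tracial projection methods and uniform property
Gamma}, preprint (2026), github.com/openai/math.

\bibitem[OPR]{OPR} E. Ortega, F. Perera and M. R{\o}rdam, \emph{The corona
factorization property, stability, and the Cuntz semigroup of a $C^*$-algebra},
Int. Math. Res. Not. (2012).

\bibitem[Po]{Po} S. Popa, \emph{A short proof of ``injectivity implies
hyperfiniteness'' for finite von Neumann algebras}, J. Operator Theory
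\textbf{16} (1986).

\bibitem[Ri]{Ri} M. A. Rieffel, \emph{The homotopy groups of the unitary groups of
non-commutative tori}, J. Operator Theory \textbf{17} (1987).

\bibitem[RR]{RR} L. Robert and M. R{\o}rdam, \emph{Divisibility properties for
$C^*$-algebras}, Proc. Lond. Math. Soc. \textbf{106} (2013).

\bibitem[R1]{R1} M. R{\o}rdam, \emph{On the structure of simple $C^*$-algebras
tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992).

\bibitem[R2]{R2} M. R{\o}rdam, \emph{Classification of nuclear, simple
$C^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

\bibitem[SV]{SV} A. Seth and E. Vilalta, \emph{Continuous functions over a pure
$C^*$-algebra}, arXiv:2602.14809.

\bibitem[Th]{Th} H. Thiel, \emph{Ranks of operators and pureness of
$C^*$-algebras}, arXiv:2610.06761.

\bibitem[T1]{T1} A. S. Toms, \emph{Flat dimension growth for $C^*$-algebras},
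J. Funct. Anal. \textbf{238} (2006).

\bibitem[T2]{T2} A. S. Toms, \emph{Comparison theory and smooth minimal
$C^*$-dynamics}, Comm. Math. Phys. \textbf{289} (2009).

\bibitem[T3]{T3} A. S. Toms, \emph{Schubert calculus and uniform property
$\Gamma$}, arXiv:2606.12188.

\bibitem[Va]{Va} A. Vaccaro, \emph{Stable rank one, tracial local homogeneity and
uniform property $\Gamma$}, arXiv:2604.24682.

\bibitem[V1]{V1} J. Villadsen, \emph{Simple $C^*$-algebras with perforation},
J. Funct. Anal. \textbf{154} (1998).

\bibitem[V2]{V2} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras},
J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[WZ]{WZ} W. Winter and J. Zacharias, \emph{Completely positive maps of
order zero}, M\"unster J. Math. \textbf{2} (2009).

\end{thebibliography}

\end{document}
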